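\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Av}{\mathbb E}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Quadrilaterals and pinned distances]{A quadrilateral inequality and the pinned distance problem on Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Borel subset of a Riemannian surface of Hausdorff dimension greater than $\frac{1+\sqrt2}{2}=1.2071\ldots$ has a pinned distance set of positive Lebesgue measure. The previous threshold was $\frac54$, both on surfaces and in the Euclidean plane. The new ingredient is an elementary bound for the number of quadrilaterals whose opposite sides have nearly equal sums. It improves the weighted $L^2$ estimate behind the exponent $\frac54$ at most frequencies.
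\end{abstract}
\maketitle

\section{Introduction}

Falconer \cite{Fal} conjectured that a compact set in $\R^n$, $n\ge2$, of Hausdorff dimension greater than $\frac n2$ determines a set of distances of positive Lebesgue measure, and he proved this above $\frac{n+1}2$. In the plane the threshold was reduced to $\frac{13}9$ by Bourgain \cite{Bou}, to $\frac43$ by Wolff \cite{Wol}, and to $\frac54$ by Guth, Iosevich, Ou and Wang \cite{GIOW}. A recent preprint of OpenAI \cite{OAI} reaches $\frac n2$ in every dimension; see also \cite{BIY,ILLLR}.

The pinned problem asks for a single point of the set from which the distances already have positive measure. Building on an identity of Liu \cite{Liu19}, the paper \cite{GIOW} gives such a point above $\frac54$. The theorem of \cite{OAI} lets both endpoints vary, and to our knowledge $\frac54$ has remained the best pinned threshold for arbitrary planar sets. Smaller thresholds are known under a hypothesis on the packing dimension, by Liu \cite{Liu26} and by Gan, Liu and Wu \cite{GLW}. For the dimension of pinned distance sets see \cite{KS,IY}.

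On a Riemannian manifold $(M,g)$ with distance function $d_g$, put
\[\Delta_{g,x}(E)=\{d_g(x,y):y\in E\}.\]
The work of Peres and Schlag \cite{PS} gives the pinned threshold $\frac{n+1}2$. Iosevich, Liu and Xi \cite{ILX} obtained $\frac54$ on surfaces, and Jian, Liu and Xi \cite{JLX} treated higher dimensions. A preprint of Barez \cite{Bar}, which we know only through its citation in \cite{Wang} and do not use, concerns Falconer's conjecture on manifolds. We prove the following.

\begin{theorem}\label{main}
Let $(M,g)$ be a smooth two-dimensional Riemannian manifold without boundary, and let $E\subset M$ be a Borel set with
\[\dim_{\mathcal H}E>\frac{1+\sqrt2}{2}.\]
Then $\Delta_{g,x}(E)$ has positive Lebesgue measure for some $x\in E$.
\end{theorem}

As far as we know this is new even in $\R^2$. Examples supported on a geodesic show that the threshold cannot be less than $1$ (see \cite{ILX}). One expects $1$ to be the truth, and we do not prove this.

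The exponent $\frac54$ comes from a bound for a weighted extension operator that holds at every frequency $\lambda$. We show that a better bound holds for most $\lambda$. To do so we average the fourth Schatten norm of the associated Gram operator over $\lambda$, which leads to counting quadruples with
\[d_g(x,y)+d_g(x',y')\ \text{ close to }\ d_g(x',y)+d_g(x,y').\]
Theorem \ref{quad} bounds this count by its trivial part, through repeated use of Cauchy--Schwarz. The trivial part is modelled on the wave envelopes of Guth, Wang and Zhang \cite{GWZ}, and the use of a higher trace to control large values is in the spirit of Guth and Maynard \cite{GM}. We then need to know that the target measure does not put its energy on the exceptional frequencies. This is a bound for a Mattila integral \cite{Mat}, and we prove it by carrying over to surfaces the recursion of \cite{OAI}, in the form explained in \cite{ILLLR}. The other tools are also borrowed. The removal of bad directions is from \cite{GIOW,Liu26}, ball inflation is from \cite{Liu26,GLW}, and regularization and the optimization over chains of scales go back to Keleti and Shmerkin \cite{KS}. Apart from textbook facts, the only result we quote without proof is the radial projection theorem of \cite{ILX}.

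Section \ref{s:quad} contains the quadrilateral inequality and Section \ref{s:setup} the microlocal setup. The operator bounds are proved in Section \ref{s:ball} and the Mattila integral is estimated in Section \ref{s:mattila}. In Section \ref{s:app} we reduce Theorem \ref{main} to two propositions, which are proved in Sections \ref{s:bad} and \ref{s:good}. A lemma on Lipschitz functions is deferred to Section \ref{s:scales}.

{\bf Notation.} Put $w=\frac{\sqrt2-1}2$, so that $4w^2=1-4w$ and $w>\frac15$. The parameter $R$ is a large power of $2$. We fix a small $\kappa$ with $1/\kappa\in\mathbb N$ and set $\zeta=\kappa^3$, $\eta=\kappa^5$. Constants in $\lesssim$ and $\sim$ may depend on the metric, the original measures and $\kappa$, but not on $R$. We write $A\lessapprox B$ if $A\lesssim R^{C\eta}B$ with $C$ absolute, and $A\approx B$ if this holds in both directions. Errors of size $O(R^{-100})$ are called negligible and are omitted. Finally $f_{[p,q]}=\min_{[p,q]}f$, $\langle t\rangle=(1+t^2)^{1/2}$, and $\Av$ is the average over $\lambda\sim R$.

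\section{A quadrilateral inequality}\label{s:quad}

From now on $g$ is a smooth metric on $B(0,100)\subset\R^2$, sufficiently close to the Euclidean metric in $C^{10}$, and $d=d_g$. Every surface has this form after magnification about a point. All measures live on $\Omega=[0,1)^2$. The exponential maps are uniformly bi-Lipschitz, so geodesic triangles satisfy
\begin{equation}\label{sine}
d(x,z)\sin\angle zxy\sim d(y,z)\sin\angle zyx .
\end{equation}
Indeed, both sides are comparable to the distance from $z$ to the extended geodesic through $x$ and $y$.

Let $0<\delta\le r$ and let $\rho>0$ be sufficiently small. Let $X,Y\subset\Omega$ have diameter at most $\rho r$ and lie at distance $\sim r$, and let $\Gamma\subset X\times Y$ be a Borel set. A \emph{quadrilateral} is a quadruple $(x,x',y,y')$ with $\{x,x'\}\times\{y,y'\}\subset\Gamma$. Put
\[\Phi=d(x,y)-d(x',y)+d(x',y')-d(x,y').\]

\begin{definition}
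A quadrilateral is \emph{trivial} if for some dyadic $\sigma$ with $(\delta/r)^{1/2}\le\sigma\lesssim1$ we have
\begin{equation}\label{triv}
\angle yxy'\le\sigma,\qquad d(x,x')\,\sigma\,(\sin\angle x'xy+\sigma)\le C\delta/\rho,
\end{equation}
or if the same holds with $(x,x')$ and $(y,y')$ interchanged. Here $C$ is a large constant.
\end{definition}

\begin{theorem}[The quadrilateral inequality]\label{quad}
For every finite measure $\nu$ without atoms,
\[\nu^4\{\text{quadrilaterals with }|\Phi|\le\delta\}\le C^{\,1+\frac{\log(r/\delta)}{\log(1/\rho)}}\ \nu^4\{\text{trivial quadrilaterals}\}.\]
\end{theorem}

\begin{proof}
Let $\mathcal T$ be the measure of the trivial quadrilaterals and put $\sigma_0=(\delta/r)^{1/2}$. Let $N_X(\theta)$ be the measure of the quadrilaterals with $|\Phi|\le\delta$ and $\angle xyx',\angle xy'x'\le\theta$. Define $N_Y(\theta)$ symmetrically. We claim that
\begin{equation}\label{descent}
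N_X(\theta)\le6\mathcal T+6N_Y(C\rho\theta),\qquad\text{and}\qquad N_X(\theta)\le 6\mathcal T\ \text{ if }\theta\le\sigma_0 .
\end{equation}
The same then holds with $X$ and $Y$ interchanged, and the theorem follows by iterating from $\theta=\pi$.

Fix $x\ne x'$ and put $s=d(x,x')$ and $V(y)=d(x',y)-d(x,y)$, so that $\Phi=V(y')-V(y)$. Consider the points $y$ with $(x,y),(x',y)\in\Gamma$ and $\angle xyx'\le\theta$. Sort them into classes according to $\lfloor V(y)/\delta\rfloor$ and to the side of the geodesic $xx'$ on which they lie. Each class interacts with at most six classes. By Cauchy--Schwarz, $N_X(\theta)$ is therefore at most $6$ times the measure of those of its quadrilaterals in which $y$ and $y'$ are in the same class.

Take such a quadrilateral. Use geodesic polar coordinates $(t,\vartheta)$ about $x$, with $\vartheta\in[0,\pi]$ measured from $x'$ on the given side. At a point with $t\sim r$, the angle $\alpha$ subtended by $x$ and $x'$ satisfies $r\alpha\sim s\sin\vartheta$, by \eqref{sine}. The first variation formula gives
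\[\partial_tV=\cos\alpha-1,\qquad |\partial_\vartheta V|\sim r\sin\alpha\sim s\sin\vartheta .\]
In particular $V$ is monotone in $\vartheta$. Now let $\alpha=\angle xyx'$ and $\sigma_1=\angle yxy'$. Move from $y$ to $y'$ first radially, by at most $\rho r$, and then along a circle. Since $|\cos\vartheta-\cos\vartheta'|\sim|\vartheta-\vartheta'|(\sin\vartheta+|\vartheta-\vartheta'|)$ on $[0,\pi]$, we get
\begin{equation}\label{branch}
\sigma_1(r\alpha+s\sigma_1)\lesssim\delta+\rho r\alpha^2 .
\end{equation}

Suppose that $\sigma_1>C_1\rho\alpha$, with $C_1$ large. Then the last term of \eqref{branch} can be absorbed. If $\sigma_1\ge\sigma_0$, this gives \eqref{triv} with $\sigma\sim\sigma_1$. If $\sigma_1<\sigma_0$, then $\alpha\le\sigma_0/\rho$, and \eqref{triv} holds with $\sigma\sim\sigma_0$.

Suppose instead that $\sigma_1\le C_1\rho\alpha$. By \eqref{sine},
\[\angle yxy'\sim\frac{d(y,y')}r\sin\angle xyy',\qquad \angle yx'y'\sim\frac{d(y,y')}r\sin\angle x'yy'.\]
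The two angles at $y$ differ by at most $\alpha$, so $\angle yx'y'\lesssim\sigma_1+\rho\alpha\lesssim\rho\theta$. Hence the quadrilateral is counted by $N_Y(C\rho\theta)$. If $\theta\le\sigma_0$, it also satisfies \eqref{triv} with $\sigma\sim\sigma_0$. This proves \eqref{descent}.
\end{proof}

\section{Microlocal setup}\label{s:setup}

\subsection{Plane waves}
For $\omega\in\mathbb T=\R/2\pi\Z$ and $x,y\in\Omega$ put
\[\phi_x(\omega)=d\big(x,(10\cos\omega,10\sin\omega)\big),\qquad \psi_{xy}=\phi_y-\phi_x .\]
Primes on these functions denote derivatives in $\omega$. For each $\omega$, the maps $x\mapsto(\phi_x,\phi_x')$ and $x\mapsto(\phi_x',\phi_x'')$ are bi-Lipschitz on $\Omega$. In the Euclidean case this follows from $\phi'=\pm10\sin\vartheta$ and $\phi''=100\cos^2\vartheta/\phi-10\cos\vartheta$, where $\vartheta$ is the angle with the inward normal of the circle, and the property is stable under perturbation. Thus, for $\psi=\psi_{xy}$,
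\begin{equation}\label{geo}
|\psi|+|\psi'|\sim|\psi'|+|\psi''|\sim|x-y|,\qquad|\psi^{(l)}|\lesssim_l|x-y| .
\end{equation}
Let $\omega_{xy}$ be the parameter at which the geodesic from $y$ through $x$ meets the circle. The critical points of $\psi$ are $\omega_{xy}$ and $\omega_{yx}$, with critical values $d(x,y)$ and $-d(x,y)$. Hence
\begin{equation}\label{geo2}
\begin{gathered}
|\psi'(\omega)|\sim|x-y|\operatorname{dist}(\omega,\{\omega_{xy},\omega_{yx}\}),\\
|\psi(\omega)-d(x,y)|\lesssim|x-y|\,|\omega-\omega_{xy}|^2 .
\end{gathered}
\end{equation}
At either endpoint, $\omega_{xy}$ is a bi-Lipschitz function of the direction of the geodesic, and $|\nabla_{x,y}\omega_{xy}|\lesssim|x-y|^{-1}$.

\subsection{Regular measures}
Fix $u\in(w,1)$. A \emph{profile} is a $1$-Lipschitz function $f$ on $[0,1]$ with $f(0)=0$ and $f(j)\ge uj$, which takes distinct values at the points of $\eta\Z\cap[0,1]$. Let $\D_j$ be the family of dyadic squares with side in $(\frac12R^{-j},R^{-j}]$, and let $Q_j(x)$ be the one containing $x$. For a measure $\mu$, let $\D_j(\mu)$ consist of those of positive mass, and choose a point $z_Q\in Q\cap\supp\mu$ in each. We call $\mu$ \emph{regular with profile $f$} if
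\[\mu(Q)\approx\mu_j:=R^{-j-f(j)}\qquad\text{for all }Q\in\D_j(\mu),\ 0\le j\le1 .\]

\begin{lemma}\label{reg}
Let $\mu^*$ be a probability measure on $\Omega$ with $\mu^*(B(x,r))\lesssim r^{1+u}$. Up to a set of mass $O(R^{-\eta/2})$, it is a sum of restrictions to disjoint sets which are regular, one for each profile in a finite family independent of $R$.
\end{lemma}

\begin{proof}
Discard the points lying in dyadic squares $Q'\subset Q$, of side at least $R^{-1}$, with $\mu^*(Q')<R^{-\eta}\mu^*(Q)|Q'|/|Q|$. They have mass $O(R^{-\eta}\log^2R)$. For every other $x$, the function $j\mapsto-\log_R\mu^*(Q_j(x))-j$ is $1$-Lipschitz and at least $uj$, up to additive errors $O(\eta)$. So it lies within $O(\eta)$ of a member of a fixed finite $\eta$-net of profiles. Sort the points accordingly. From each class, keep removing any dyadic square of side at least $R^{-1}$ in which what remains of the class has positive mass less than $R^{-\eta}\mu^*(Q)$. A square is removed at most once, so each class loses $O(R^{-\eta}\log R)$.
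\end{proof}

\subsection{Tests and symbols}
Let $\mu$ be regular with profile $f$, and let $0\le p\le q\le1$. The \emph{tube test} $(p,q)$ has \emph{level} $q$. It is the following function of $Q\in\D_q(\mu)$ and $\omega$:
\[R^{f_{[p,q]}-f(q)}\sum_{Q'\in\D_q(\mu):\ |z_Q-z_{Q'}|\le10R^{-p}}\big\langle R^{q-\eta}\psi'_{z_Qz_{Q'}}(\omega)\big\rangle^{-2}.\]
The \emph{slab test} $(p,q)$ has level $p$. It is the following function of $Q\in\D_p(\mu)$ and $\omega$:
\[R^{q+f_{[p,q]}}\mu_p^{-1}\iint_{Q\times Q}\big\langle R^{q-\eta}\psi_{xy}(\omega)\big\rangle^{-2}d\mu(x)\,d\mu(y).\]
By \eqref{geo}, two points at distance $R^{-i}$ give an angular bracket term whose $\omega$-integral is $\lessapprox\min(1,R^{i-q})$. Summing over dyadic distances, we see that each test has integral $\lesssim R^{C_0\eta}$, with $C_0$ absolute. Put $\Theta=R^{(C_0+1)\eta}$. We say that $\omega$ \emph{passes} a test at $x$ if its value, for the square of its level containing $x$, is at most $K\Theta$. The constant $K\ge1$ is independent of $R$ and may be enlarged during an argument. If $\omega$ passes the tube test $(p,q)$ at $x$, then
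\begin{equation}\label{tube}
\{y:\ |x-y|\le6R^{-p},\ |\psi_{xy}'(\omega)|\lessapprox R^{-q}\}
\end{equation}
meets $\lessapprox R^{f(q)-f_{[p,q]}}$ squares of $\D_q(\mu)$, and so has mass $\lessapprox R^{-q-f_{[p,q]}}$.

A real function of $\omega$ has \emph{order} $\gamma\ge0$ if its $l$-th derivative is $O_l(R^{l\gamma})$ for all $l\ge0$. A test $n(\omega)$ satisfies $|n^{(l)}|\lesssim_lR^{l\gamma}n$ with $\gamma=\max(q-p-\eta,0)$. Therefore passing is stable, with a larger $K$, when $\omega$ moves by $O(R^{-\gamma})$. Moreover the \emph{cutoff} $\chi(n/K\Theta)$ of the test has order $\gamma$, where $0\le\chi\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$.

A \emph{symbol} $b(x,\omega)$ is a product of boundedly many factors $b_c(Q_c(x),\omega)$, each with its own level $c$ and order. The order of $b$ is the largest order of a factor. A \emph{derived symbol} is obtained by replacing factors $b_c$ of order $\gamma$ with $R^{-l\gamma}\partial_\omega^lb_c$. This preserves orders and does not enlarge supports. For $X\subset\Omega$ define
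\[\E_X^bv(\omega)=\lambda^{1/2}\int_Xe^{i\lambda\phi_x(\omega)}b(x,\omega)v(x)\,d\mu(x).\]
We write $\|\E_X^bv\|$ for the norm in $L^2(\mathbb T)$ and $\|\E_X^b\|$ for the operator norm from $L^2(\mu)$. Both depend on $\lambda$. If $Q\in\D_j$, the factors of level at most $j$ are bounded functions of $\omega$ alone on $Q$. They can therefore be \emph{dropped} in upper bounds for $|\E_Q^bv|$.

\subsection{Stationary phase}
The second part of the next lemma is the variable coefficient form of the reversed expansion in \cite{OAI,ILLLR}.

\begin{lemma}\label{sp}
Let $X,Y$ be discs or squares of diameter $\lesssim r$ at distance $\sim r$, carrying measures $\nu,\mu$. Let $b,b'$ be symbols of order at most $\gamma$, and suppose that $\lambda\lesssim R$ and $\lambda r\gtrsim R^{2\gamma+\eta}$. Up to negligible errors the following hold.

{\rm(a)} For $x\in X$ and $y\in Y$,
\[\lambda\int e^{i\lambda\psi_{xy}}b(x,\omega)b'(y,\omega)\,d\omega=(\lambda/r)^{1/2}\sum_\pm e^{\pm i\lambda d(x,y)}A_\pm(x,y,\lambda),\]
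where $|\partial_\lambda^lA_\pm|\lesssim_l\lambda^{-l}$. The amplitude $A_+$ vanishes unless $\omega_{xy}$ lies in the supports of $b(x,\cdot)$ and $b'(y,\cdot)$. The same holds for $A_-$ with $\omega_{yx}$.

{\rm(b)} There are weights $\varpi_n\ge0$ with $\sum\varpi_n\lesssim1$, unimodular functions $e_n,e_n'$, and derived symbols $b_n,b_n'$ from a finite list, all independent of $\lambda$, such that
\begin{multline*}
\Big|\iint_{X\times Y}e^{i\lambda d(x,y)}b(x,\omega_{xy})b'(y,\omega_{xy})\overline{v(x)}\,d\nu(x)\,d\mu(y)\Big|\\
\le(r/\lambda)^{1/2}\sum_n\varpi_n\int|\E_X^{b_n}(e_nv)|\,|\E_Y^{b_n'}e_n'|\,d\omega .
\end{multline*}
The $\varpi_n,e_n,e_n'$ do not depend on the particular values of the factors of $b$ and $b'$.
\end{lemma}

\begin{proof}
Near $\omega_{xy}$ use the Morse coordinate $s$ defined by $\psi_{xy}=d(x,y)(1-s^2)$. The change of variables is smooth at scale $1$ in $\omega$ and at scale $r$ in $(x,y)$. Put $\Lambda=\lambda d(x,y)$. For compactly supported $B$ of order $\gamma$ we have the expansion
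\[\Lambda^{1/2}\int e^{-i\Lambda s^2}B(s)\,ds=c_0\sum_{l<N}\frac{B^{(2l)}(0)}{l!\,(4i\Lambda)^{l}}+O(R^{C-N\eta}),\qquad c_0\ne0 .\]
The other critical point is similar, and the remaining $\omega$ contribute negligibly. This proves (a).

For (b), let $B$ be $b\,b'$ times a bump function in $s$. Apply the expansion to $\sum_{l<N}B^{(2l)}/(l!\,(-4i\Lambda)^l)$. The two series are formally inverse, so the result is $c_0B(0)$ up to a negligible error. Returning to $\omega$, we have written $e^{i\lambda d(x,y)}B(0)$ as a finite sum of terms
\[(\lambda r)^{1/2}\int e^{i\lambda\psi_{xy}}A(x,y,\omega)\,b_n(x,\omega)b_n'(y,\omega)\,d\omega\]
with bounded coefficients depending only on $\lambda$, $r$ and $R$. Each $A$ is smooth at scale $r$ in $(x,y)$, uniformly in $\omega$. Cut $A$ off to a neighbourhood of $X\times Y$ and expand it in a Fourier series in $(x,y)$.
\end{proof}

A \emph{Whitney pair} consists of two dyadic squares of the same side which do not touch, but whose parents touch or coincide. If $Q\in\D_p$ and $q\ge p$, then $Q\times Q$ is the disjoint union of the products of touching or equal squares of $\D_q$, and of Whitney pairs of side at least that of $\D_q$.

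\section{Ball inflation and a refinement}\label{s:ball}

\subsection{One step}
Let $I_t=[K^{-1}R^{t-\eta},KR^t]$.

\begin{lemma}\label{ball}
Let $\mu$ be regular with profile $f$. Let $p\le q$, $2q-p\le t\le1$ and $Q\in\D_p$. Suppose that $b$ has order at most $t-q$ and vanishes unless the tube test $(p,q)$ is passed. Put
\[D=R^{f(q)-f_{[p,q]}},\qquad S(\lambda)=\sum_{Q'\in\D_q,\ Q'\subset Q}\|\E^b_{Q'}v\|^2 .\]
Then $\|\E_Q^bv\|^2\lessapprox DS(\lambda)$ for $\lambda\in I_t$. Moreover, with $K$ doubled on the right,
\[\int_{I_t}\|\E^b_Qv\|^4\,d\lambda\lessapprox D\int_{I_t}S(\lambda)^2\,d\lambda .\]
\end{lemma}

\begin{proof}
Expand $\|\E_Q^bv\|^2$ into the terms $\int\E^b_{Q'}v\,\overline{\E^b_{Q''}v}\,d\omega$, and let $\psi=\phi_{z_{Q'}}-\phi_{z_{Q''}}$. Where $|\psi'|\gtrsim R^{2\eta-q}$, the phase has derivative $\gtrsim R^{t-q+\eta}$ in absolute value. Its higher derivatives are $O(\lambda R^{-p})$ and $q-p\le t-q$, so each integration by parts gains $R^{-\eta}$. We may therefore insert a smooth cutoff to $|\psi'|\lesssim R^{2\eta-q}$. By \eqref{tube}, for each $\omega$ every contributing square then has $\lessapprox D$ partners. Cauchy--Schwarz gives the first inequality.

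For the second, split the integrand according to the integer $l=\lfloor R^q\psi(\omega)\rfloor$, and write the result as $\sum_l\Sigma_l(\lambda)$. The function $\Sigma_l/\lambda$ has spectrum in $R^{-q}(l+O(1))$. After multiplication by a smooth cutoff to $I_t$, the $\Sigma_l$ are thus orthogonal up to an overlap $\lessapprox1$. For fixed $\omega$ and $l$, a square has $\lessapprox1$ partners by \eqref{geo}, so $|\Sigma_l|\lessapprox S$. Also $\sum_l|\Sigma_l|\lessapprox DS$ as before. Hence $\sum_l|\Sigma_l|^2\lessapprox DS^2$.
\end{proof}

\subsection{Iteration}
In the rest of this section $\lambda\sim R$, and the operators are formed with a regular measure $\nu$ of profile $h$. A \emph{chain} from $j$ to $c$ is a sequence $j=c_0<\dots<c_n\le c$ with $2c_{l+1}-c_l\le1$. Its \emph{cost} is
\[(c-c_n)+\sum_{l<n}\big(h(c_l)-h_{[c_l,c_{l+1}]}\big).\]
Let $m(j,c)$ be the infimum of the costs. A step costs at most its length, so $m(j,c')\le m(j,c)+m(c,c')$. Merging two steps does not increase the cost, and cutting a chain at $1-\eta$ adds at most $\eta$. So there is always a chain of cost at most $m(j,c)+2\eta$ with $O(\log(1/\eta))$ steps. We call such a chain \emph{efficient}. The tests of a chain are the tube tests $(c_l,c_{l+1})$.

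\begin{lemma}\label{chain}
Take a chain from $j$ to $c$ with cost $\mathfrak m$ and $O(\log(1/\eta))$ steps. Let $b$ be derived from the product of the cutoffs of its tests. We allow further factors of level at most $c_1$ and order at most $1-c_1$. Let $\chi(\omega)$ have order at most $1-c$ and be supported on an arc of length $\lessapprox R^{c-1}$. Then
\[\|\chi\,\E_Q^b\|^2\lesssim R^{\mathfrak m-h(j)+\kappa/2}\qquad(Q\in\D_j).\]
\end{lemma}

\begin{proof}
On a square of $\D_{c_l}$, drop the factors of level at most $c_l$, but keep $\chi$. What remains has order at most $1-c_{l+1}$. By Lemma \ref{ball} we can pass to squares of $\D_{c_{l+1}}$ at the price of a factor $\lessapprox R^{h(c_{l+1})-h_{[c_l,c_{l+1}]}}$. On a square of $\D_{c_n}$, Cauchy--Schwarz gives the bound $\lessapprox R\cdot R^{c-1}\nu_{c_n}=R^{c-c_n-h(c_n)}$. Multiply these bounds and use $\eta\log(1/\eta)\ll\kappa$.
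\end{proof}

\subsection{A better bound for most frequencies}
Suppose that $\beta,k,a,L,H$ satisfy, with $j_0=1-2\beta$,
\begin{equation}\label{scales}
\begin{gathered}
\tfrac15\le\beta\le k\le\tfrac12,\qquad k\le a\le j_0,\qquad 2a-k\le1,\\
h(k)=h(a)=h_{[k,1-\beta]}=L,\qquad h(1-\beta)=h_{[j_0,1-\beta]}=H .
\end{gathered}
\end{equation}
Put $m=m(1-\beta,1)$. Let $b^\nu$ be the product of the cutoffs of the following tube tests:
\begin{enumerate}
\item[(i)] $(k,a)$, if $k<a$;
\item[(ii)] $(j_0,1-\beta)$, and the tests of an efficient chain from $1-\beta$ to $1$;
\item[(iii)] all $(p,q)$ with $p,q\in a+\eta\Z$, $a\le p\le j_0$ and $0<q-p\le\beta$.
\end{enumerate}
The cutoffs in (ii) and (iii) have order at most $\beta-\eta$, and $b^\nu$ has order at most $\frac12-\eta$.

\begin{proposition}\label{refined}
Let $b$ be derived from $b^\nu$. For $P\in\D_k(\nu)$ we have
\[\|\E^b_P\|^2\lessapprox R^{m-H+\kappa}+\mathcal N_P(\lambda),\]
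where
\[\Av\sum_P\mathcal N_P^4\lessapprox R^{1-2L-\min(h_{[1-\beta,1]},\ L+a-j_0)} .\]
\end{proposition}

\begin{proof}
The order of $b$ is at most $1-a$, and $h(a)=h_{[k,a]}$. So Lemma \ref{ball} gives $\|\E_P^b\|\lessapprox\max\|\E_Q^b\|$, the maximum being over $Q\in\D_a$ contained in $P$. Drop the factor (i). Decompose the kernel of $(\E_Q^b)^*\E_Q^b$ into Whitney pairs and touching or equal squares of $\D_{j_0}$. The latter part has norm at most $9\max_{Q'\in\D_{j_0}}\|\E^b_{Q'}\|^2$. Lemma \ref{chain}, applied to the chain (ii) from $j_0$ to $1$, bounds this by $O(R^{m-H+\kappa})$.

There are $O(\log R)$ possible sides $r=R^{-j}$ for a Whitney pair, with $a\le j\le j_0+O(1/\log R)$. For each side, a square belongs to $O(1)$ pairs. Cut each pair into $\lessapprox1$ pairs $(X,Y)$ of diameter at most $\rho r$, where $\rho=R^{-\eta}$. Since $\lambda r\gtrsim R^{2\beta}$, Lemma \ref{sp}(a) applies. So we may take for $\mathcal N_P$ the largest norm of an operator $M$ on $L^2(\nu)$ with kernel
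\[(\lambda/r)^{1/2}e^{\pm i\lambda d(x,y)}A_\pm(x,y,\lambda)\,1_{X\times Y}(x,y),\qquad X,Y\subset P .\]
We treat the plus sign, the other being symmetric. The kernel is supported on the set $\Gamma$ of pairs for which $\omega_{xy}$ passes the tests (iii) at both $x$ and $y$. Use $\|M\|^4\le\operatorname{tr}(MM^*)^2$, insert a smooth cutoff to $\lambda\sim R$, and integrate by parts in $\lambda$. With $\delta=R^{\eta-1}$, Theorem \ref{quad} gives
\begin{equation}\label{trace}
\Av\|M\|^4\lesssim R^{2+2j}\,\nu^4\{\text{quadrilaterals with }|\Phi|\le\delta\}\lesssim R^{2+2j}\,\nu^4\{\text{trivial}\}.
\end{equation}

It remains to count trivial quadrilaterals, summed over all $(X,Y)$ with the given $j$. Fix $x$ and a sector at $x$ of angle $\alpha$. We claim that the points $y$ of the sector with $(x,y)\in\Gamma$ have mass
\begin{equation}\label{sector}
\lessapprox R^{-j-L}\max(\alpha,R^{-\beta}).
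\end{equation}
If there is such a point $y_0$, choose a test $(p,q)$ in (iii) with $r\le R^{-p}\approx r$ and $R^{p-q}\approx\max(\alpha,R^{-\beta})$. By \eqref{geo2} all the points in question lie in the set \eqref{tube} for $\omega=\omega_{xy_0}$. Since $[p,q]\subset[a,1-\beta]$, we have $h_{[p,q]}\ge L$, and \eqref{sector} follows. The same bound holds with $x$ and $y$ interchanged, so it suffices to treat the first alternative in \eqref{triv}.

Fix $\sigma$, and suppose that $d(x,x')\sim R^{-i}$ with $j\le i\le1$, where $i=1$ includes all smaller distances. Put $\alpha=\min(1,R^{i-1}/\sigma)$. By \eqref{triv}, $y$ lies in two sectors at $x$ of angle $\lessapprox\alpha$ determined by $x'$. Then $y'$ lies in a sector of angle $2\sigma$ determined by $y$. Also $R^{(j-1)/2}\lessapprox\sigma\lessapprox\alpha$. Integrating in the order $y',y,x',x$, we obtain the bound
\[\lessapprox R^{-i-h(i)}R^{-2j-2L}\max(\alpha,R^{-\beta})\max(\sigma,R^{-\beta}).\]
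If $i\ge1-\beta$, the product of the two maxima is $\lesssim\alpha\sigma+R^{-\beta}\lesssim R^{i-1}$. If $i<1-\beta$, then $h(i)\ge L$, and the product is $\lessapprox\alpha\sigma R^{1-j-2\beta}\le R^{i-1+j_0-a}$. Insert these bounds in \eqref{trace} and sum over the logarithmically many $\sigma$, $i$ and $j$.
\end{proof}

\section{The Mattila integral}\label{s:mattila}

The scheme of this section is that of \cite{OAI,ILLLR}. We give the proof because we need it on a surface and in a local form. Let $\mu$ be regular with profile $f$. Scales now belong to the grid $\eta\Z\cap[0,1]$. Minima of $f$ are taken over the grid, which changes them by at most $\eta$. Let $\ell(c)$ be the largest element of the grid such that $f\ge f(c)$ at all grid points within $\ell(c)$ of $c$. The \emph{list} of $[a,t]$ consists of the following tests of level $c$, for $a<c<t$ and $0<\gamma\le\ell(c)+\zeta$:
\begin{itemize}
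\item the tube tests $(c-\gamma,c)$ with $\gamma\le\min(c-a,\,t-c-\zeta)$;
\item the slab tests $(c,c+\gamma)$ with $\gamma\le\min(t-c,\,c-a-\zeta)$.
\end{itemize}
The list shrinks when $[a,t]$ does. The product $b_{a,t}$ of its cutoffs has order at most $(t-a-\zeta)/2$ when $t-a\ge\zeta$.

\begin{proposition}\label{mattila}
Let $b$ be derived from $b_{0,1}$ and let $|v|\le1$. For every real $k\in[0,1]$ and $Q\in\D_k$,
\[\Av\|\E_Q^bv\|^4\lesssim\mu_k^2\,R^{-2f_{[k,1]}+5\kappa}.\]
\end{proposition}

\subsection{Two quantities}
A symbol has \emph{type} $[a,t]$ if its factors have levels $c\in(a,t)$ and orders at most
\[\gamma_c=\min(\ell(c)+\zeta,\ t-c),\]
and if for each $c$ the product of the factors of level $c$ vanishes unless the listed tests of that level are passed. Dropping the factors of level at most $a'$ turns type $[a,t]$ into type $[a',t]$. Let
\[F(a,t)=\sup\ \mu_a^{-2}R^{-t}\int_{I_t}\|\E_Q^bv\|^4\,d\lambda,\]
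where $Q\in\D_a$, $|v|\le1$, and $b$ has type $[a,t]$. Let $F^*(a,t)$ be the supremum over those $b$ of order at most $(t-a)/2$.

Given a Whitney pair $(X,Y)$ of side $r\in[\frac12R^{-a-\eta},R^{-a}]$, let $\Gamma_{a,t}$ be the set of $(x,y)\in X\times Y$ such that $\omega_{xy}$ passes the list of $[a,t]$ at both $x$ and $y$. Let
\[T(a,t)=\sup_{(X,Y)}\ \mu_a^{-2}R^{a+t}\,\mu^4\big\{(x,y),(x',y')\in\Gamma_{a,t}:\ |d(x,y)-d(x',y')|\le R^{-t}\big\}.\]
These quantities depend on $K$ and on the constants in the symbol bounds. Each inequality below holds for any choice of these constants on the left, with larger ones on the right. The number of steps will depend only on $\kappa$, so this causes no difficulty.

For a measure $\Delta$ on $\R$, let $\mathcal C_\delta(\Delta)=\Delta^2\{|s-s'|\le\delta\}$. We use freely that $\mathcal C_\delta(\Delta)^{1/2}$ is comparable to the $\ell^2$ norm of the masses of the $\delta$-intervals, and that $\mathcal C_\delta(\Delta)\sim\delta\int_{|\lambda|\le1/\delta}|\widehat\Delta|^2$.

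The triangle inequality gives, for $a\le a'\le t$ and $a\le t'\le t$,
\begin{equation}\label{crude}
\begin{gathered}
F(a,t)\lessapprox R^{4(a'-a)}F(a',t),\qquad T(a,t)\lessapprox R^{t-t'}T(a,t'),\\
F(a,t)+T(a,t)\lessapprox R^{2(t-a)-2f(a)}.
\end{gathered}
\end{equation}

\subsection{Four inequalities}

\begin{lemma}\label{moves}
Let $t-a\ge\zeta$.

{\rm(a)} If the tube test $(a,c)$ is in the list of $[a,t]$, then symbols of order at most $t-c$ contribute $\lessapprox R^{f(c)-f_{[a,c]}}F(c,t)$ to $F(a,t)$.

{\rm(b)} If the slab test $(c,t)$ is in the list of $[a,t]$, then $T(a,t)\lessapprox R^{f(c)-f_{[c,t]}}T(a,c)$.

{\rm(c)} $T(a,t)\lesssim T(a,t-\eta)+R^{C\eta}F^*(a,t)$.

{\rm(d)} If $a<a'<t$, then symbols of order at most $(t-a')/2-\eta$ contribute
\[\lessapprox F(a',t)+\max_{a\le j<a'}T(j,t)\]
to $F(a,t)$.
\end{lemma}

\begin{proof}
Part (a) is the second inequality of Lemma \ref{ball}, since $Q$ contains $\lessapprox\mu_a/\mu_c$ squares of $\D_c(\mu)$.

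(b) Consider squares $P\subset X$ and $P'\subset Y$ of $\D_c(\mu)$ whose product contains a pair $(x_0,y_0)\in\Gamma_{a,t}$, and put $\omega=\omega_{x_0y_0}$. On $P\times P'$ we have $|\omega_{xy}-\omega|\lesssim R^{-c}/r$. Hence $P\times P'\subset\Gamma_{a,c}$ with a larger $K$. Moreover, by \eqref{geo2},
\[d(x,y)=\phi_y(\omega)-\phi_x(\omega)+O(R^{-2c}/r),\qquad R^{-2c}/r\lesssim R^{-t}.\]
Apply Minkowski's inequality in $y$ and the slab test for $P$. The image $\Delta_{P,P'}$ of $\mu|_P\times\mu|_{P'}$ under $d$ then satisfies
\[\mathcal C_{R^{-t}}(\Delta_{P,P'})\lessapprox\mu_c^3R^{-t-f_{[c,t]}}=\mu_c^4R^{c-t+f(c)-f_{[c,t]}}.\]
By Cauchy--Schwarz the same bound holds for coincidences between two such products. There are none unless the two distances agree to within $O(R^{-c})$. The number of pairs of products for which they do is $\lessapprox\mu_c^{-4}\mu_a^2R^{-a-c}T(a,c)$. This proves (b).

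(c) Let $\Delta$ be the image under $d$ of $b_{a,t}(x,\omega_{xy})b_{a,t}(y,\omega_{xy})\,\mu|_X\times\mu|_Y$. It suffices to bound $\mu_a^{-2}R^a\int_{|\lambda|\le R^t}|\widehat\Delta|^2$. The range $|\lambda|\le R^{t-\eta}$ contributes $\lesssim T(a,t-\eta)$. In the remaining range Lemma \ref{sp}(b) gives
\[|\widehat\Delta(\lambda)|^2\lesssim\frac r\lambda\sum_n\varpi_n\|\E_X^{b_n}e_n\|^2\|\E_Y^{b_n'}e_n'\|^2 ,\]
and Cauchy--Schwarz bounds its contribution by $R^{C\eta}F^*(a,t)$.

(d) Expand $\|\E_Q^bv\|^2$ over Whitney pairs and touching or equal squares of $\D_{a'}$. The latter give at most $9\sum_{Q'\in\D_{a'}}\|\E_{Q'}^bv\|^2$, which contributes $\lessapprox F(a',t)$. To a Whitney pair of side about $R^{-j}$ apply Lemma \ref{sp}(a). The amplitude $A_+$ is supported in $\Gamma_{j,t}$, and so is $A_-$ after interchanging the two squares. Squaring and integrating by parts in $\lambda$, we find that the mean square of this term over $I_t$ is $\lessapprox\mu_j^2T(j,t)$. There are $\lessapprox\mu_a/\mu_j$ such pairs, and Minkowski's inequality finishes the proof.
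\end{proof}

\subsection{Proof of Proposition \ref{mattila}}
Put $B(a,t)=-2f_{[a,t]}+\kappa(t-a)+3\kappa$. We prove by induction on $t-a$ that
\begin{equation}\label{ind}
T(a,t)\lesssim R^{B(a,t)-\kappa\zeta/2},\qquad F(a,t)\lesssim R^{B(a,t)}.
\end{equation}
The proposition follows on rounding $k$ up to the grid. If $t-a\le\kappa$, then \eqref{ind} follows from \eqref{crude}. So let $t-a>\kappa$ and $z=(a+t)/2$. Note that $\eta\ll\kappa\zeta$ and $\zeta\ll\kappa^2$. Thus we can afford a loss $R^{O(\eta)}$ when the interval is shortened by $\zeta$, and a loss $R^{O(\zeta)}$ when it is shortened by a third.

\emph{The bound for $T$.} Let $c$ minimize $f$ on $[a+\zeta,t-\zeta]$, and put $\epsilon=f(c)-f_{[a,t]}$. Then $0\le\epsilon\le\zeta$ and $\ell(c)+\zeta\ge\min(c-a,t-c)$.

If $|c-z|\le2\zeta$, use \eqref{crude} to lower $t$ to $2c-a-5\zeta$, and then use (b). This gives $T(a,t)\lessapprox R^{10\zeta}T(a,c)$, which suffices.

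Suppose that $|c-z|>2\zeta$. If $c>z$, put $t'=c$. If $c<z$, let $t'$ be the first point of $[t-\zeta,t]$ where $f\le f(c)$, or $t$ if there is none. Either $t'=t$ or (b) applies, so $T(a,t)\lessapprox R^{\epsilon}T(a,t')$. Also $f\ge f(c)-\eta$ on $[a+\zeta,t']$. Iterating (c), we get
\[T(a,t)\lessapprox R^\epsilon\Big(T(a,a+4\zeta)+\max_{a+4\zeta<t''\le t'}F^*(a,t'')\Big).\]
The first term is acceptable by \eqref{crude}. Fix $t''$. If $t''\le t-\zeta$, let $a'$ be the last point of $[a,a+\zeta]$ where $f\le f(c)$, or $a$ if there is none. If $t''>t-\zeta$, then $c<z-2\zeta$, and we put $a'=c$. In both cases either $a'=a$, or the tube test $(a,a')$ is in the list of $[a,t'']$ and $(t''-a)/2\le t''-a'$. So (a) gives $F^*(a,t'')\lessapprox R^\epsilon F(a',t'')$. The interval $[a',t'']$ is shorter than $[a,t]$ by at least $\zeta$, and $f\ge f(c)-\eta$ on it. Since $2\epsilon-2f(c)=-2f_{[a,t]}$, the induction hypothesis gives the bound for $T(a,t)$.

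\emph{The bound for $F$.} Call a level $c$ \emph{rough} if $\gamma_c>(t-a)/2-\zeta$. Then $c<z+\zeta$ and $\ell(c)>(t-a)/2-2\zeta$. Two rough levels are more than $(t-a)/2-2\zeta$ apart, since otherwise $f$ would take the same value at both. Let $c$ be the last rough level, or $a$ if there is none.

If $c>z-2\zeta$, any other rough level is less than $a+3\zeta$. Use \eqref{crude} to raise $a$ to $a+4\zeta$. The remaining symbol has order at most $t-c$, the tube test $(a+4\zeta,c)$ is listed, and $f_{[a+4\zeta,c]}=f(c)$. So (a) gives $F(a,t)\lessapprox R^{16\zeta}F(c,t)$, which suffices.

If $a<c\le z-2\zeta$, then $c$ is the only rough level and $f_{[a,c]}=f(c)$. By (a) we can replace $a$ with $c$ at a loss $\lessapprox1$. This suffices if $c\ge a+\zeta$.

We are left with $a\le c<a+\zeta$ and a symbol of type $[c,t]$ and order at most $(t-a)/2-\zeta$. Apply (d) on $[c,t]$ with $a'=a+\zeta$. The term $F(a+\zeta,t)$ is handled by induction. The terms $T(j,t)$ are handled by the first bound in \eqref{ind}, which is now known for $j\ge a$. \qed

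\section{Application to pinned distance sets}\label{s:app}

Let $E$ be as in Theorem \ref{main}, and choose $u\in(w,1)$ with $1+u<\dim_{\mathcal H}E$. By countable stability, there is a point every neighbourhood of which meets $E$ in dimension greater than $1+u$. Magnifying about it puts us in the setting of Section \ref{s:quad}. Frostman's lemma gives probability measures $\mu^*,\nu^*$ on compact subsets of $E\cap\Omega$ with
\begin{equation}\label{frost}
\mu^*(B(x,r))+\nu^*(B(x,r))\lesssim r^{1+u}.
\end{equation}
We may assume that they are supported in two discs which are small compared with the distance between them. Then all $\omega_{xy}$ with $x\in\supp\nu^*$ and $y\in\supp\mu^*$ lie in a short arc.

Write $d^x_*$ for the pushforward under $y\mapsto d(x,y)$. Let $\Pi_R$ be a smooth Littlewood--Paley projection to $|\lambda|\sim R$ on the line. Let $\mu$ and $\nu$ be regular pieces of $\mu^*$ and $\nu^*$ from Lemma \ref{reg}, with profiles $f$ and $h$. Given finitely many tests for $\nu$ and for $\mu$, call $(x,y)$ \emph{good} if $\omega_{xy}$ passes the former at $x$ and the latter at $y$, with $K=1$. Otherwise call it \emph{bad}.

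\begin{proposition}[Bad pairs]\label{bad}
There is $c>0$ such that, for any finite family of tests whose size is independent of $R$,
\[(\nu\times\mu)\{\text{bad pairs}\}\lesssim R^{-c\eta}.\]
\end{proposition}

\begin{proposition}[Good pairs]\label{good}
There are a finite family of tests, whose scales depend only on $f,h,\kappa$, and a function $0\le W(x,y)\le1$ equal to $1$ on good pairs, such that
\[\int\big\|\Pi_R\,d^x_*\big(W(x,\cdot)\mu\big)\big\|_{L^1}\,d\nu(x)\lesssim R^{-(u-w)/4+C\kappa}.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\kappa$ small compared with $u-w$. The operators $\Pi_R$ are uniformly bounded from finite measures to $L^1$. Summing the two propositions over the boundedly many pairs of pieces, and adding the errors from Lemma \ref{reg}, we find $\epsilon>0$ such that
\[\int\|\Pi_R\,d^x_*\mu^*\|_{L^1}\,d\nu^*(x)\lesssim R^{-\epsilon}.\]
So for $\nu^*$-almost every $x$, the Littlewood--Paley series of $d^x_*\mu^*$ converges in $L^1$. For such $x\in E$, the probability measure $d^x_*\mu^*$ is absolutely continuous, and it is supported in $\Delta_{g,x}(E)$.
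\end{proof}

\section{$L^1$ estimate for bad pairs}\label{s:bad}

Let $\pi^x(y)=\exp_x^{-1}y/|\exp_x^{-1}y|$. We use the following case of the extension to surfaces of Orponen's radial projection theorem \cite{Orp}.

\begin{theorem}[{\cite[Theorem 9.2]{ILX}}]\label{radial}
Let $\mu^*,\nu^*$ be measures with disjoint compact supports in a small chart of a Riemannian surface, satisfying \eqref{frost} with $u>0$. Then for some $p>1$,
\[\int\|\pi^x_*\mu^*\|_{L^p(S^1)}^p\,d\nu^*(x)<\infty .\]
The same holds with $\mu^*$ and $\nu^*$ interchanged.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{bad}]
By Chebyshev's inequality, the set of $\omega$ that fail some test at $x$ has measure $O(R^{-\eta})$. So does the corresponding set of directions at $x$. By H\"older's inequality, the pairs that fail at $x$ have $\nu\times\mu$ measure
\[\lesssim R^{-\eta(1-1/p)}\int\|\pi^x_*\mu^*\|_{L^p}\,d\nu^*(x)\lesssim R^{-\eta(1-1/p)}.\]
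Failures at $y$ are treated in the same way.
\end{proof}

\section{$L^2$ estimate for good pairs}\label{s:good}

We prove Proposition \ref{good}. The scales are supplied by the following lemma, whose proof is in Section \ref{s:scales}.

\begin{lemma}\label{choice}
For every profile $h$ there is $\beta\in[0,\frac12]$ with $m(0,1-\beta)=0$ and the following property. If $m=m(1-\beta,1)>w$, then there are $k,a,L,H$ satisfying \eqref{scales} and
\begin{equation}\label{numer}
L+m-H\le w,\qquad \min\big(h_{[1-\beta,1]},\ L+a-j_0\big)\ge1-4w .
\end{equation}
\end{lemma}

Put $u_1=(u+w)/2$. By conjugation we need only consider positive $\lambda$.

\subsection{Two cases that need only ball inflation}
We first show that, whenever $\frac12\le c\le1$ and $1-c\le j\le1$, there is a choice of $W$ for which the integral in Proposition \ref{good} is
\begin{equation}\label{easy}
\lesssim R^{(f(j)+m(0,c)-u)/2+\kappa}.
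\end{equation}
Use the tests for $\nu$ of an efficient chain from $0$ to $c$. Let $b$ be the product of their cutoffs, which has order at most $\frac12-\eta$, and let $W=b(x,\omega_{xy})$. For $Q\in\D_j(\mu)$ put
\[U_Q(x,\lambda)=\int_Qe^{i\lambda d(x,y)}W(x,y)\,d\mu(y).\]
Divide $\mathbb T$ into arcs $\tau$ of length $\sim\min(1,R^{c-1+\eta})$, and sort the pins according to the arc containing $\omega_{xz_Q}$. For the pins attached to $\tau$, all $\omega_{xy}$ with $y\in Q$ lie in $2\tau$. So we may multiply $b$ by a smooth cutoff equal to $1$ on $2\tau$ and supported in $3\tau$. Apply Lemma \ref{sp}(b), duality and Lemma \ref{chain}, and then sum over $\tau$. This gives
\[\int|U_Q(x,\lambda)|^2d\nu(x)\lesssim R^{m(0,c)+\kappa}\sum_n\varpi_n\int\Big|\int_Qe^{i\lambda\phi_y(\omega)}e_n'(y)\,d\mu(y)\Big|^2d\omega .\]
Let $\varphi$ be a bump function supported in $(0,\infty)$. By \eqref{geo}, integration by parts in $\lambda$ or in $\omega$ gives
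\[\Big|\iint e^{i\lambda\psi_{yy'}(\omega)}\varphi(\lambda/R)\,d\omega\,d\lambda\Big|\lesssim R\,\langle R|y-y'|\rangle^{-10}.\]
Together with \eqref{frost}, this yields
\[\int_{\lambda\sim R}\int|U_Q|^2\,d\nu\,d\lambda\lesssim R^{m(0,c)-u+\kappa}\mu(Q).\]
The function $\Pi_Rd^x_*(W\mu|_Q)$ is negligible outside an interval of length $\lessapprox R^{-j}$. Apply Cauchy--Schwarz and Plancherel to each of the $\lessapprox\mu_j^{-1}$ squares, and sum. Since $R^{-j}\mu_j^{-1}=R^{f(j)}$, we obtain \eqref{easy}.

If $m\le w$, then $m(0,1)\le w$, and we use \eqref{easy} with $j=0$ and $c=1$. If $f(j)\le u_1$ for some $j\ge\beta$, we use it with this $j$ and $c=1-\beta$. Proposition \ref{good} follows in both cases.

\subsection{The main case}
Now suppose that $m>w$ and $f_{[\beta,1]}>u_1$, and take the scales of Lemma \ref{choice}. For $\nu$ use the tests of $b^\nu$ and the tube test $(0,k)$. For $\mu$ use the list of $[0,1]$ and the tube tests $(0,q)$ with $q\in\eta\Z\cap[0,k]$. Say that $P\in\D_k(\nu)$ and $Q\in\D_k(\mu)$ are \emph{linked} if $P\times Q$ contains a good pair. Put
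\[W(x,y)=b^\nu(x,\omega_{xy})\,b_{0,1}(y,\omega_{xy})\]
on linked products, and $W=0$ elsewhere. With $U(x,\lambda)=\int e^{i\lambda d(x,y)}W\,d\mu(y)$, it suffices by Cauchy--Schwarz and Plancherel to prove
\begin{equation}\label{goal}
\int_{\lambda\sim R}\int|U|^2\,d\nu\,d\lambda\lesssim R^{w-u_1+C\kappa}.
\end{equation}

Fix $P$. Group the squares $Q$ linked to $P$ according to $\lfloor R^kd(z_P,z_Q)\rfloor$. For $x\in P$, the contributions of the groups to $U(x,\cdot)$ have boundedly overlapping spectra, so we may estimate them separately. Let $\tau_{PQ}$ be the arc of length $R^{\eta-k}$ centred at $\omega_{z_Pz_Q}$. On $P\times Q$, the parameter $\omega_{xy}$ lies in the middle half of this arc. So we may multiply $b_{0,1}$ on $Q$ by a smooth cutoff to $\tau_{PQ}$, which has order $k-\eta\le\frac12-\eta$. Within one group the arcs have overlap $\lessapprox1$, by \eqref{geo} and \eqref{geo2}. Apply Lemma \ref{sp}(b) and duality to each group, and sum over the groups and over $P$. The left side of \eqref{goal} is then $\lessapprox$ a convex combination of quantities
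\begin{equation}\label{pairing}
\Av\sum_P\|\E_P^b\|^2\,\mathsf e_P,\qquad \mathsf e_P=\sum_{Q\text{ linked to }P}\ \int_{\tau_{PQ}}|\E_Q^{b'}v|^2\,d\omega .
\end{equation}
Here $b$ is derived from $b^\nu$, $b'$ is derived from $b_{0,1}$, and $|v|=1$. The operators $\E_P$ and $\E_Q$ are formed with $\nu$ and $\mu$ respectively.

\begin{lemma}\label{energy}
With $S_Q=\|\E_Q^{b'}v\|^2$, for every $\lambda\sim R$,
\[\sum_P\mathsf e_P\lessapprox R^L\sum_QS_Q,\qquad\sum_P\mathsf e_P^2\lessapprox\mu_k^{-1}\sum_QS_Q^2 .\]
\end{lemma}

\begin{proof}
Suppose that $P,Q$ are linked and $\omega\in\tau_{PQ}$. Then $|\psi'_{z_Pz_Q}(\omega)|\lessapprox R^{-k}$. By stability, $\omega$ passes the tube test $(0,k)$ on $P$ and the tube tests $(0,q)$ on $Q$. So for fixed $Q$ and $\omega$, \eqref{tube} allows only $\lessapprox R^{h(k)}=R^L$ squares $P$. This proves the first bound.

For the second, expand $\mathsf e_P^2$ as a sum over $Q,Q'$ and an integral over $\omega,\omega'$. By symmetry we may keep only the terms with $S_{Q'}\le S_Q$. Split according to $|\omega-\omega'|\approx R^{-q}$, with $q\in\eta\Z\cap[0,k]$, the last class including all smaller differences. Fix $Q,Q',\omega,\omega'$. A contributing $P$ lies in two tubes of width $\approx R^{-k}$. Since $\omega$ and $\omega'$ lie in a short arc, \eqref{geo2} shows that their intersection has diameter $\lessapprox R^{q-k}$. So there are $\lessapprox R^q$ such $P$. If there is one, then $|\psi'_{z_Qz_{Q'}}(\omega)|\lessapprox R^{-q}$. For fixed $Q$ and $\omega$, the tube test $(0,q)$ shows that this holds for $\lessapprox R^{-q}\mu_k^{-1}$ squares $Q'$. For each of them the integral in $\omega'$ is at most $S_{Q'}\le S_Q$. Integrating in $\omega$ and summing over $Q$ and $q$ completes the proof.
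\end{proof}

Since $k\ge\beta$, Proposition \ref{mattila} gives $\Av S_Q^2\lesssim\mu_k^2R^{-2u_1+5\kappa}$. Hence
\[\Av\sum_P\mathsf e_P\lesssim R^{L-u_1+C\kappa},\qquad\Av\sum_P\mathsf e_P^2\lesssim R^{-2u_1+C\kappa}.\]
Now insert Proposition \ref{refined} in \eqref{pairing}. By \eqref{numer}, its first term contributes
\[\lesssim R^{m-H+L-u_1+C\kappa}\le R^{w-u_1+C\kappa}.\]
Also by \eqref{numer}, $\Av\sum_P\mathcal N_P^4\lessapprox R^{4w-2L}$. So H\"older's inequality gives
\begin{align*}
\Av\sum_P\mathcal N_P\mathsf e_P&\le\Big(\Av\sum_P\mathcal N_P^4\Big)^{1/4}\Big(\Av\sum_P\mathsf e_P\Big)^{1/2}\Big(\Av\sum_P\mathsf e_P^2\Big)^{1/4}\\
&\lesssim R^{(w-L/2)+(L-u_1)/2-u_1/2+C\kappa}=R^{w-u_1+C\kappa}.
\end{align*}
This proves \eqref{goal}, and with it Proposition \ref{good}. \qed

\section{Choice of scales}\label{s:scales}

It is convenient to reverse the variable. Put $G(z)=h(1-z)$ and $\mathcal M(z,z')=m(1-z',1-z)$. Then $G$ is $1$-Lipschitz, $G(1)=0$ and $G(z)\ge w(1-z)$. A step is now an interval $[z,z']$ with $z'\le2z$, and it costs $G(z')-G_{[z,z']}$. Call $z\in[0,\frac12]$ a \emph{barrier} if $G\ge G(z)$ on $[z,2z]$. The barriers form a closed set containing $0$. The next two lemmas are variants of the estimates for the total drop in \cite{KS}; compare \cite{GLW}.

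\begin{lemma}\label{barrier}
Suppose that $G(z)=G_{[z/2,z]}$, and let $z_1$ be the largest barrier in $[0,z/2]$. Then $\mathcal M(z_1,z)=0$ and $G(z_1)\le G(z)+z-2z_1$.
\end{lemma}

\begin{proof}
The inequality follows from $G(z_1)\le G(2z_1)$. If $z_1=z/2$, a single step of cost zero joins $z_1$ to $z$. Otherwise start at a point $y_0$ slightly larger than $z_1$. As long as $y_l<z/2$, let $y_{l+1}$ minimize $G$ on $[y_l,2y_l]$. These steps cost nothing. Since $y_l$ is not a barrier, $G(y_{l+1})<G(y_l)$, and hence $y_{l+2}>2y_l$. So we eventually reach $[z/2,z]$, and a last step to $z$ costs nothing. Let $y_0\to z_1$.
\end{proof}

\begin{lemma}\label{drop}
For $0\le z\le1$,
\[2\mathcal M(0,z)\le z+G(z)-G(0),\qquad 3\mathcal M(0,z)\le z+2G(z)-G(0)-G_{[0,z]} .\]
\end{lemma}

\begin{proof}
Twice the cost of a step $[y,y']$ is at most $y'-y+G(y')-G(y)$. Summing over a chain that comes arbitrarily close to $0$ gives the first bound.

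Let $\Psi(z)$ be the right side of the second bound. We move from $z>0$ to a point $z'<z$ with $3\mathcal M(z',z)\le\Psi(z)-\Psi(z')$. If $z$ does not minimize $G$ on $[z/2,z]$, let $z'$ be a minimizer. The step costs $G(z)-G(z')\le z-z'$, and the required inequality follows from $G_{[0,z']}\ge G_{[0,z]}$. If $z$ does minimize $G$ on $[z/2,z]$, let $z'=z_1$ be given by Lemma \ref{barrier}. Then $\mathcal M(z',z)=0$, and
\[G(z')-G(z)\le z-2z',\qquad G(z')-G(z)\le z'+G_{[0,z']}-G_{[0,z]} .\]
Adding these gives $\Psi(z')\le\Psi(z)$. Any two consecutive moves at least halve $z$. Since $\mathcal M(0,z)$ and $\Psi(z)$ tend to $0$ with $z$, the second bound follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{choice}]
Let $\beta$ be the largest barrier, and put $H=G(\beta)$ and $j_0=1-2\beta$. Lemma \ref{barrier} with $z=1$ gives $m(0,1-\beta)=0$ and $H\le1-2\beta$. The barrier property says that $h_{[j_0,1-\beta]}=H$.

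Suppose that $m=\mathcal M(0,\beta)>w$. Then $\beta\ge m>w>\frac15$. Let $G_*=G(z_*)$ be the minimum of $G$ on $[0,\beta]$. Since $G(0)\ge w$, Lemma \ref{drop} gives
\begin{equation}\label{two}
H+\beta\ge2m+w,\qquad 3m\le\beta+2H-w-G_* .
\end{equation}
Insert $H\le1-2\beta$ and $H\le G_*+\beta-z_*$ in the second inequality. This gives $3m\le1-z_*-w$, so $1-z_*\ge4w$ and
\begin{equation}\label{gstar}
h_{[1-\beta,1]}=G_*\ge w(1-z_*)\ge4w^2=1-4w .
\end{equation}
Inserting only $H\le1-2\beta$ gives $H-m-\beta\ge2m+w+G_*-1\ge-w$. So $L_1=H-m+w$ satisfies $\beta\le L_1<H$. Define
\[L=\min\big(L_1,\ h_{[1/2,1-\beta]}\big).\]
The first inequality in \eqref{numer} holds by this choice. If $L<L_1$, then $j_0>\frac12$ and $L$ is attained in $[\frac12,j_0]$. In that case, by \eqref{two},
\begin{equation}\label{Llow}
L\ge H-(j_0-\tfrac12)=H+2\beta-\tfrac12\ge\beta+3w-\tfrac12 .
\end{equation}
Thus $L\ge\beta$ in all cases.

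Let $a$ be the last point of $[0,1-\beta]$ where $h\le L$. Let $k$ be the last point of $[0,\min(a,\frac12)]$ where $h\le L$. Then $a<j_0$ and $h(k)=h(a)=h_{[k,1-\beta]}=L$. Also $k\ge h(k)\ge\beta$, and $2a-k\le2-5\beta<1$. So \eqref{scales} holds.

It remains to bound $L+a-j_0$. If $L=L_1$, then $a\ge L$, and \eqref{two} gives
\[L+a-j_0\ge2(H+\beta-m)+2w-1\ge6w-1 .\]
If $L<L_1$, then $a\ge\frac12$, and \eqref{two} and \eqref{Llow} give
\[L+a-j_0\ge H+4\beta-1\ge6w-1 .\]
Since $6w-1>1-4w$, this and \eqref{gstar} prove the second inequality in \eqref{numer}.
\end{proof}

\begin{remark}
The exact value of $w$ enters only through \eqref{gstar}; every other step needs only $w\ge\frac15$. The gap between $\frac{1+\sqrt2}2$ and $\frac65$ is therefore due to profiles whose minimum over the fine scales is smaller than $u$. We do not know how to remove it.
\end{remark}

\end{document}
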